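\documentclass[a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,mathrsfs,enumitem}
\setlist[enumerate]{label=\textup{(\textit{\alph*})},parsep=0pt}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{problem}{Problem}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathscr X}
\newcommand{\E}{\mathscr E}
\newcommand{\Pol}{\mathscr P}
\newcommand{\Sub}{\mathscr S}
\newcommand{\Hs}{\mathscr H}
\newcommand{\Ch}{\mathscr C}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\title{Invariant Subspaces for Differentiation\\ on the Smooth Disc Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{quotation}\small\noindent\textbf{Abstract.}
We determine all invariant subspaces for differentiation on the smooth disc algebra $A^\infty$ whose spectrum is not the whole plane. Apart from one explicit family, they correspond bijectively to the global solutions of infinite mass of an obstacle problem. Those with a prescribed spectrum form either a single chain or a fan of chains indexed by a convex curve, and we find the order type of each chain. This gives a necessary and sufficient condition for spectral synthesis. Every invariant subspace is an intersection of those classified here, but the intersections realize the invariant subspace lattice of every operator on the space of rapidly decreasing sequences. In particular, a conjecture of Avelin is false.
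\end{quotation}

\section{Introduction}

We take up the following question of Bergman, recorded as Problem~B in \cite{Av}.

\begin{problem}
Let $U$ be the unit disc and let $A^\infty$ be the Fr\'echet space of holomorphic functions in $U$ whose derivatives of every order are bounded. Describe the invariant subspaces for $Df=f'$ on $A^\infty$.
\end{problem}

Here an \emph{invariant subspace} is a closed subspace $Y\ne A^\infty$ with $DY\subset Y$; we admit $Y=0$. Its \emph{spectrum} is the set of $\lambda$ for which $D-\lambda$ is not a bijection of $Y$. This is either $\C$ or a discrete set of eigenvalues (Proposition~\ref{stable}). In the second case we regard it as a \emph{divisor} $\Lambda$, a discrete set with multiplicities $\Lambda(\lambda)$, so that $z^ke^{\lambda z}\in Y$ exactly when $k<\Lambda(\lambda)$. The closed span of these functions is denoted by $\E(\Lambda)$. The problem of \emph{spectral synthesis} is to decide when $Y=\E(\Lambda)$.

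For $C^\infty(0,1)$ the theory has developed in three steps. Aleman and Korenblum \cite{AK} found the subspaces with empty spectrum. Aleman, Baranov, and Belov \cite{ABB} showed that a subspace with discrete spectrum is generated by its exponentials and its part with empty spectrum, unless the spectrum has critical density. Baranov and Belov \cite{BB} then characterized the spectra for which this remains true. These works, like the abstract theory of \cite{AB}, depend on function theory on the real line, in particular on de~Branges spaces. For the space of all holomorphic functions in a bounded convex domain, Krasichkov-Ternovskii \cite{K1} proved that synthesis holds for one convolution equation and fails in general.

For $A^\infty$, the first of the three steps was taken by Avelin \cite{Av}. Let $A_K^\infty$ be the ideal of functions vanishing to infinite order on $K\subset\partial U$, and put $S_a^t(z)=\exp\{-t(a+z)/(a-z)\}$. He proved that the nonzero invariant subspaces with empty spectrum are the spaces $S_a^tA_a^\infty$, where $|a|=1$ and $t\ge0$. He also conjectured that every invariant subspace without eigenvectors is an ideal.

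Our results are stated in terms of the dual space. Let $\X$ consist of the entire functions with $|F(\lambda)|\le C(1+|\lambda|)^ne^{|\lambda|}$ for some $C$ and $n$. It is the dual of $A^\infty$ under the pairing
\begin{equation}\label{pair}
\langle f,F\rangle=\sum_k a_kF^{(k)}(0),\qquad f(z)=\sum_k a_kz^k,
\end{equation}
and $D^*$ is multiplication by $\lambda$. Let $\Pol$ denote the polynomials. For $0\ne F\in\X$ put
\[
Y_F=(\Pol F)^\perp=\{f\in A^\infty\colon\langle D^nf,F\rangle=0\text{ for }n=0,1,2,\ldots\}.
\]

Write $dA$ for area measure and $d\mu=dA/|\lambda|$, so that $\mu=\Delta|\lambda|$. Let $\delta_\Lambda$ be the counting measure of a divisor $\Lambda$. By a \emph{solution} we mean a subharmonic function $u$ in $\C$ which satisfies the obstacle problem
\begin{equation}\label{obst}
u\le|\lambda|,\qquad\Delta u=2\pi\delta_\Lambda+\mu|_{E_u},\qquad E_u=\{\lambda\colon u(\lambda)=|\lambda|\}.
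\end{equation}
We call $u$ \emph{infinite} if $\mu(E_u)=\infty$, and \emph{finite} otherwise. Let $\X_u$ consist of the entire functions with $|F|\le C(1+|\lambda|)^ne^u$ for some $C$ and $n$.

\begin{thmA}
The invariant subspaces with spectrum $\Lambda$ are precisely the following.
\begin{enumerate}
\item $Y_F$, where $F\in\X$ has divisor $\Lambda$ and $|\lambda|^ke^{-|\lambda|}|F(\lambda)|$ is unbounded for some $k$.
\item $\X_u^\perp$, where $u$ is an infinite solution of \eqref{obst}.
\end{enumerate}
No subspace is of both kinds. For infinite solutions $u$ and $v$, we have $\X_u^\perp\subset\X_v^\perp$ if and only if $u\ge v$.
\end{thmA}

When $\Lambda$ is empty, (\textit a) gives the spaces $A_a^\infty$. The solution $|\lambda|$ gives $Y=0$. The spaces $S_a^tA_a^\infty$ with $t>0$ come from the solutions
\[
u(\lambda)=|\lambda|-2\big[(|\im\sqrt{a\lambda}|-c)^+\big]^2,\qquad c>0,
\]
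for which $E_u$ is bounded by a parabola with focus at $0$.

The two parameters $a$ and $t$ have counterparts for every spectrum. A \emph{generating function} for $\Lambda$ is an entire function of exponential type at most $1$ whose divisor is exactly $\Lambda$; we identify constant multiples. Say that $\Lambda$ is \emph{rigid} if it has at most one generating function, and \emph{movable} otherwise. In the movable case, let $F_0$ be a generating function with conjugate indicator diagram $K$. By Hadamard's theorem the generating functions are
\[
F_b(\lambda)=e^{b\lambda}F_0(\lambda),\qquad b\in B=\{b\colon K+b\subset\bar U\}.
\]
Since the disc is strictly convex, the compact convex set $B$ has interior points. The type of $F_b$ is $1$ exactly when $b\in\partial B$.

\begin{thmB}
Suppose $\E(\Lambda)\ne A^\infty$, and order the invariant subspaces with spectrum $\Lambda$ by inclusion. The smallest of them is $\E(\Lambda)$.
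\begin{enumerate}
\item If $\Lambda$ is rigid, they form a single chain.
\item If $\Lambda$ is movable, they form a union of chains $\Ch_b$, $b\in\partial B$, each beginning with $\E(\Lambda)$. Two members other than $\E(\Lambda)$ are comparable only if they lie in the same chain, and different chains share only $\E(\Lambda)$.
\item Let $\Ch$ be one of these chains. Let $F$ be $F_b$ in the movable case, and the generating function, if there is one, in the rigid case. If $F$ exists and belongs to $\X$, then $Y_F$ is the largest member of $\Ch$, and $\Ch$ is either a single point or order isomorphic to $[0,1]$. Otherwise $\Ch$ is order isomorphic to $[0,\infty)$.
\end{enumerate}
\end{thmB}

\begin{cor}
Suppose $\E(\Lambda)\ne A^\infty$. Then $\E(\Lambda)$ is the only invariant subspace with spectrum $\Lambda$ if and only if $\Lambda$ has a generating function and, for every generating function $F$, we have $F\in\X$ and the polynomials are dense in $\{H\text{ entire}\colon HF\in\X\}$.
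\end{cor}

The last space carries the weak* topology of $\X$, transported by $H\mapsto HF$. Thus, as in \cite{BB}, synthesis is reduced to weighted polynomial approximation.

For example, $\{\pi,2\pi,3\pi,\ldots\}$ has no generating function, by Lindel\"of's theorem. It is therefore the spectrum of a chain of type $[0,\infty)$. The zero set of $e^{\omega\lambda}-1$, where $0<|\omega|<2$, is movable, and $B$ is the lens $\bar U\cap(\bar U-\omega)$. Each $\Ch_b$ is a continuum which begins with the span of the periodic exponentials and ends with $\{f\colon D^nf(b)=D^nf(b+\omega)\text{ for all }n\}$. So synthesis can fail at arbitrarily low density.

We describe the subspaces with spectrum $\C$ only as intersections. The next theorem shows why a list cannot be expected. Let $s$ be the space of rapidly decreasing sequences.

\begin{thmC}\hfill
\begin{enumerate}
\item Every invariant subspace is a countable intersection of invariant subspaces with discrete spectrum.
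\item For every continuous linear operator $T$ on $s$ there are invariant subspaces $Y_0\subset Y_1$ without eigenvectors such that $D$ on $Y_1/Y_0$ is similar to $T$.
\item Some nonzero invariant subspace has no eigenvectors and no common zero in $\bar U$, and is not an ideal.
\end{enumerate}
\end{thmC}

Several ingredients are borrowed. Stable submodules, and the auxiliary entire function in Lemma~\ref{dom}, come from \cite{K2}; a similar function drives de~Branges' ordering theorem. We estimate it by Cauchy transforms, following \cite{ABBH}. Obstacle problems are familiar from the asymptotics of weighted Bergman kernels \cite{HM}. Their global solutions for a quadratic obstacle were found by Sakai \cite{Sa} in the plane, and the Alt-Caffarelli-Friedman formula is used to compare global solutions in \cite{EFW}.

Section~\ref{ex} shows that the spaces listed in Theorem~A have the stated properties, and proves Theorem~C. Section~\ref{disc} shows that the list is complete. In Section~\ref{chains} we deduce Theorem~B and its corollary from two comparison results, which are proved in Section~\ref{mono}.

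\section{Examples of Invariant Subspaces}\label{ex}

For $n\in\mathbb Z$, let $X_n$ be the Banach space of entire functions with
\[
\|F\|_{X_n}=\sup\,(1+|\lambda|)^{-n}e^{-|\lambda|}|F(\lambda)|<\infty.
\]
The elements of $A^\infty$ are the power series with coefficients in $s$. Cauchy's estimates and Stirling's formula therefore show that \eqref{pair} identifies the dual with $\X=\bigcup X_n$, and that the equicontinuous sets are the bounded subsets of the $X_n$. By the Krein-\v Smulian theorem, a subspace $N\subset\X$ is weak*-closed (we say \emph{closed}) if and only if it contains the locally uniform limit of each of its sequences that is bounded in some $X_n$.

Thus $Y\mapsto Y^\perp$ is a bijection from the invariant subspaces to the nonzero closed $\Pol$-submodules of $\X$. The divisor $\Lambda$ of a nonzero submodule $N$ records the least order of vanishing of its elements at each point. An \emph{extra zero} of $F\in N$ is a point $\zeta$ at which the order of $F$ exceeds $\Lambda(\zeta)$. We call $N$ \emph{stable} if $F/(\lambda-\zeta)\in N$ whenever $\zeta$ is an extra zero of $F\in N$.

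\begin{prop}\label{stable}
Let $Y$ be an invariant subspace and let $\Lambda$ be the divisor of $N=Y^\perp$. The spectrum of $Y$ is $\Lambda$ if $N$ is stable, and $\C$ otherwise.
\end{prop}

\begin{proof}
Since $\langle z^ke^{\zeta z},F\rangle=F^{(k)}(\zeta)$, the eigenvalues and their multiplicities are given by $\Lambda$. For $\zeta\notin\Lambda$ consider the condition
\begin{equation}\label{div}
G\in\X,\quad(\lambda-\zeta)G\in N\quad\Longrightarrow\quad G\in N.
\end{equation}
It holds if $(D-\zeta)Y=Y$, by duality. Conversely, assume \eqref{div}, let $f\in Y$, and solve $(D-\zeta)h=f$ in $A^\infty$. Then $h$ annihilates the elements of $N$ that vanish at $\zeta$, so $h-ce^{\zeta z}\in Y$ for some $c$. Hence \eqref{div} holds exactly when $\zeta$ is outside the spectrum.

It remains to show that $N$ is stable if \eqref{div} holds at one point $\zeta_0\notin\Lambda$. For $F,G\in N$, the expression
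\begin{equation}\label{bez}
H_\zeta=\frac{F(\zeta)G-G(\zeta)F}{\lambda-\zeta}
\end{equation}
is an entire function of $\zeta$ with values in some $X_n$. Its Taylor coefficients $c_k$ at $\zeta_0$ satisfy $(\lambda-\zeta_0)c_k-c_{k-1}\in N$, where $c_{-1}=0$. By induction all $c_k$ lie in $N$, and so does every $H_\zeta$. If $\zeta_1$ is an extra zero of $G$ but not of $F$, then $H_\zeta/F(\zeta)\to G/(\lambda-\zeta_1)$ as $\zeta\to\zeta_1$.
\end{proof}

\begin{prop}\label{princ}
Let $0\ne F\in\X$.
\begin{enumerate}
\item The spectrum of $Y_F$ is the divisor of $F$.
\item $\Pol F$ is closed if and only if $F\notin X_{-k}$ for some $k$.
\end{enumerate}
\end{prop}

\begin{proof}
(\textit a) Let $N$ be the closure of $\Pol F$ and suppose $F(\zeta)\ne0$. The functions $G\in\X$ for which \eqref{bez} lies in $N$ form a closed subspace containing $\Pol F$, hence containing $N$. This gives \eqref{div}.

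(\textit b) If $F\notin X_{-k}$, each $\Pol F\cap X_n$ has finite dimension, so $\Pol F$ is closed. Otherwise $\Pol F$ is a subspace of $X_0$ of countably infinite dimension, and it is not closed by Baire's theorem.
\end{proof}

\begin{lem}\label{red}
Let $N\ne0$ be a stable submodule, closed or not, which is not of the form $\Pol F$.
\begin{enumerate}
\item Some nonzero $G_0\in N\cap X_0$ has infinitely many extra zeros.
\item For each $n\ge1$ there is a polynomial $Q$ of degree $n$ such that every $G\in N\cap X_n$ equals $PG_0+QG_1$, where $\deg P<n$ and $G_1\in N$. The coefficients of $P$ and the norm $\|G_1\|_{X_0}$ are at most $C_n\|G\|_{X_n}$.
\end{enumerate}
\end{lem}

\begin{proof}
(\textit a) Suppose each nonzero element has finitely many extra zeros. By stability, some $F\in N$ has none. Every other nonzero element is $Pe^{b\lambda}F$ with $P\in\Pol$. Here $b=0$, since otherwise $F+Pe^{b\lambda}F$ has infinitely many extra zeros. So $N=\Pol F$, a contradiction. Hence some nonzero element has infinitely many extra zeros, and dividing out finitely many of them brings it into $X_0$.

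(\textit b) Let $Q$ have $n$ simple zeros at which $G_0\ne0$, and let $P$ interpolate $G/G_0$ at these points.
\end{proof}

Fix an entire function $\Pi$ with divisor $\Lambda$ and put $\ell=\log|\Pi|$. Let $\Sub$ be the set of functions $v\le|\lambda|$, $v\not\equiv-\infty$, for which $v-\ell$ is subharmonic. At points of $\Lambda$, a difference $v-u$ means $(v-\ell)-(u-\ell)$.

\begin{lem}\label{comp}\hfill
\begin{enumerate}
\item A function $u\in\Sub$ is a solution if and only if $u-\ell$ is harmonic in the open set $\{u<|\lambda|\}$. In that case $u-\ell$ is continuous.
\item If $u$ is a solution and $v\in\Sub$, then $(v-u)^+$ is subharmonic.
\item If moreover $u$ is infinite and $(v-u)^+=O(\log|\lambda|)$, then $v\le u$.
\end{enumerate}
\end{lem}

\begin{proof}
(\textit a) Necessity is clear. Conversely, the Riesz measure $\nu$ of $u-\ell$ is supported in $E_u$, and the restriction of $u-\ell$ to $E_u$ is continuous. By the continuity principle \cite[Theorem 3.1.3]{Ra}, $u-\ell$ is continuous. Off $\Lambda$, the nonnegative function $|\lambda|-u$ is subharmonic where it is positive, hence subharmonic. Thus $\nu\le\mu$. It follows that $|\lambda|-u$ is locally in $W^{2,2}$ off $\Lambda\cup\{0\}$. Its Laplacian therefore vanishes almost everywhere on its zero set, and $\nu=\mu|_{E_u}$.

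(\textit b) The function $v-u$ is upper semicontinuous, subharmonic off $E_u$, and nonpositive on $E_u$.

(\textit c) Put $w=(v-u)^+$ and $m=\lim_{r\to\infty}\max_{|\lambda|=r}w/\log r$. Suppose $m>0$. Then $\tilde w(\zeta)=w(1/\zeta)+m\log|\zeta|$ extends subharmonically to $0$ and has no point mass there. Jensen's inequality, applied to its Riesz potential, shows that $e^{-p\tilde w}$ is integrable near $0$ for every $p>0$. Take $p=3/m$. Since $w=0$ on $E_u$, the substitution $\zeta=1/\lambda$ gives $\mu(E_u)<\infty$, a contradiction. So $m=0$ and $w$ is constant, hence zero.
\end{proof}

For $v\in\Sub$, let $\Hs_v$ consist of the entire functions $G$ with
\[
\int|G|^2e^{-2v}(1+|\lambda|)^{-2n}\,dA<\infty\quad\text{for some }n.
\]
Such functions vanish on $\Lambda$, and they belong to $\X$ by the mean value inequality.

We use the Ohsawa-Takegoshi theorem in the following form \cite{Oh}. If $v$ is subharmonic in $\C$ and $v(\zeta)>-\infty$, there is an entire $G$ with $G(\zeta)=e^{v(\zeta)}$ for which $\int|G|^2e^{-2v}(1+|\lambda-\zeta|^2)^{-2}\,dA$ is at most an absolute constant. After scaling, we obtain for each $v\in\Sub$ and $\zeta\in\C$ a function $G\in\Hs_v$ with
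\begin{equation}\label{OT}
\int\frac{|G|^2e^{-2v}}{(1+|\lambda|)^4}\,dA\le C,\qquad\|G\|_{X_2}\le C,\qquad|G(\zeta)|\ge\frac{e^{v(\zeta)}}{(1+|\zeta|)^2},
\end{equation}
where $C$ is absolute.

\begin{prop}\label{Xu}
Let $u$ be an infinite solution.
\begin{enumerate}
\item $\X_u=\Hs_u$ is a closed stable submodule with divisor $\Lambda$, and it is not of the form $\Pol F$.
\item If $v\in\Sub$ and $\Hs_v\subset\X_u$, then $v\le u$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{OT}, $\Hs_u\ne0$. Since $u-\ell$ is continuous, zeros in excess of $\Lambda$ can be divided out in $\Hs_u$. So $\Hs_u$ is stable with divisor $\Lambda$.

Suppose $\Hs_u=\Pol F$. The Hilbert space defined by the integral in \eqref{OT} then has at most countable dimension, hence finite dimension. Now \eqref{OT} gives $u-\log|F|\le O(\log|\lambda|)$. This subharmonic function has Riesz measure $\mu|_{E_u}$, which must therefore be finite, a contradiction.

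Let $0\ne G\in\Hs_u$ with $\|G\|_{X_0}\le1$, so that $\log|G|\in\Sub$. The function $w=(\log|G|-u)^+$ is subharmonic, and $e^{2w}\le1+|G|^2e^{-2u}$. The mean value inequality gives $w=O(\log|\lambda|)$, so $|G|\le e^u$ by Lemma~\ref{comp}. Lemma~\ref{red} now yields
\begin{equation}\label{ptw}
|G|\le C_n\|G\|_{X_n}(1+|\lambda|)^ne^u\qquad(G\in\Hs_u\cap X_n,\ n\ge1).
\end{equation}
Hence $\Hs_u=\X_u$, and this space is closed. In (\textit b), \eqref{OT} and \eqref{ptw} give $v\le u+O(\log|\lambda|)$, and Lemma~\ref{comp} applies.
\end{proof}

These propositions prove all of Theorem~A except the completeness of the list.

\begin{proof}[Proof of Theorem C]
(\textit a) We have $Y=\bigcap Y_F$, where $F$ ranges over the nonzero elements of $Y^\perp$. Countably many $F$ suffice because $A^\infty$ is separable and metrizable.

(\textit b) Put $a_j=e^{i/j}$ and $K=\{1,a_1,a_2,\ldots\}$. The map $Jf=(f(a_j))_{j\ge1}$ is continuous from $A_{\{1\}}^\infty$ to $s$. Let $Y_0=A_K^\infty$ and
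\[
Y_1=\{f\in A_{\{1\}}^\infty\colon JD^{n+1}f=TJD^nf\text{ for }n=0,1,2,\ldots\}.
\]
These subspaces are invariant and contain no exponential. On $Y_1$ we have $JD=TJ$, and the kernel of $J$ is $Y_0$. By the open mapping theorem it suffices to show that $JY_1=s$.

Given $x\in s$, prescribe $D^nf(a_j)=(T^nx)_j$ and $D^nf(1)=0$, and express these data as derivatives with respect to arc length. For each order they decrease rapidly in $j$, while $|a_j-a_k|\ge c\min(j,k)^{-2}$ for $j\ne k$. By Whitney's theorem they are the jet on $K$ of a function in $C^\infty(\partial U)$. By \cite{ATW}, every such jet is the jet of a function in $A^\infty$, provided that
\[
\int_I\log\frac1{\operatorname{dist}(\zeta,K)}\,|d\zeta|\le C|I|\log\frac C{|I|}
\]
for all arcs $I$. This holds here. The part of $I$ with $0\le\arg\zeta\le|I|^2$ contributes $O(|I|^2\log(C/|I|))$, and $K$ cuts the rest into $O(|I|^{-2})$ arcs.

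(\textit c) In the spirit of the counterexamples of \cite{K1}, let
\[
Y=\{f\colon D^nf(1)=D^nf(-1)\text{ and }D^nf(i)=-D^nf(-i)\text{ for all }n\}.
\]
The equations $e^{2\lambda}=1$ and $e^{2i\lambda}=-1$ are incompatible, so $Y$ has no eigenvectors. If $\wp$ has periods $2$ and $4i$, then $f(z)=\wp(z-1-i)-\wp(z-1+i)$ is holomorphic near $\bar U$ and lies in $Y$. Its derivatives have no common zero in $\bar U$. Some derivative $h$ has $h(1)\ne0$, and then $zh\notin Y$.
\end{proof}

\section{Subspaces with Discrete Spectrum}\label{disc}

Throughout this section $Y$ has spectrum $\Lambda$, so that $N=Y^\perp$ is closed and stable. The continuous function
\[
M(\zeta)=\sup\{|F(\zeta)|\colon F\in N,\ \|F\|_{X_2}\le1\}
\]
allows us to test membership in $N$ by size alone.

\begin{lem}\label{dom}
Let $v\in\Sub$.
\begin{enumerate}
\item If $\Hs_v\subset N$, then $e^v\le C(1+|\lambda|)^2M$ in $\C$, with $C$ absolute.
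\item If $e^v\le C|\lambda|^kM$ for some $C$, $k$ and all large $|\lambda|$, then $\Hs_v\subset N$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (\textit a) follows from \eqref{OT}. For (\textit b), fix $G\in\Hs_v$ and $f=\sum a_kz^k\in Y$. Put
\[
\psi(\lambda)=e^{-2|\lambda|}\sum_k\frac{k!}{\gamma_k}a_k\bar\lambda^k,\qquad\gamma_k=\int|\lambda|^{2k}e^{-2|\lambda|}\,dA=\frac{2\pi(2k+1)!}{4^{k+1}}.
\]
Since $k!/\gamma_k\le1/k!$, we have $\psi=O(|\lambda|^{-j}e^{-|\lambda|})$ for every $j$. Integration in polar coordinates gives $\langle f,H\rangle=\int H\psi\,dA$ for $H\in\X$. The Cauchy transforms
\[
C_H(\zeta)=\int\frac{H(\lambda)\psi(\lambda)}{\lambda-\zeta}\,dA(\lambda)
\]
satisfy $|C_H(\zeta)|\le C_n\|H\|_{X_n}/(1+|\zeta|)$ and $C_{\lambda H}=\zeta C_H+\langle f,H\rangle$. For $F\in N$ it follows that $C_F=\zeta^{-j}C_{\lambda^jF}$, and so
\begin{equation}\label{decay}
|C_F(\zeta)|\le C_j\|F\|_{X_2}|\zeta|^{-j}\qquad(F\in N\cap X_2,\ j\ge0).
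\end{equation}

For $\zeta\notin\Lambda$, choose $F\in N$ with $F(\zeta)\ne0$ and define
\[
\rho(\zeta)=\Big\langle f,\frac{G-G(\zeta)F/F(\zeta)}{\lambda-\zeta}\Big\rangle=C_G(\zeta)-\frac{G(\zeta)}{F(\zeta)}C_F(\zeta).
\]
By stability this does not depend on $F$. Near any point we may use an $F$ which has no extra zero there. Then $G/F$ is holomorphic near that point, because $G$ vanishes on $\Lambda$. Hence $\rho$ extends to an entire function.

Now choose $F$ with $\|F\|_{X_2}\le1$ and $|F(\zeta)|\ge M(\zeta)/2$. By \eqref{decay} and the hypothesis, for every $j$ and almost all large $\zeta$,
\[
|\zeta\rho(\zeta)+\langle f,G\rangle|\le|C_{\lambda G}(\zeta)|+C_j|G(\zeta)|e^{-v(\zeta)}|\zeta|^{-j}.
\]
For large $j$, the mean of the right side over $R<|\zeta|<2R$ tends to $0$ as $R\to\infty$. The mean of the entire function $\zeta\rho(\zeta)+\langle f,G\rangle$ is $\langle f,G\rangle$. Therefore $\langle f,G\rangle=0$, and $G\in N$.
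\end{proof}

\begin{proof}[Proof of Theorem A]
If $N=\Pol F$, Proposition~\ref{princ} shows that $Y$ is as in (\textit a). Assume otherwise, and let $\mathscr F=\{v\in\Sub\colon\Hs_v\subset N\}$. By Lemma~\ref{dom}, $\mathscr F$ contains $\log|G|$ for every nonzero $G\in N$ with $\|G\|_{X_0}\le1$. Such $G$ exist by Lemma~\ref{red}.

The functions $v-\ell$, $v\in\mathscr F$, are locally uniformly bounded above, by the maximum principle. Let $u-\ell$ be their regularized supremum. Then $u\in\Sub$ and $e^u\le C(1+|\lambda|)^2M$. Thus $u$ is the largest element of $\mathscr F$.

Each point where $u<|\lambda|$ lies in a small disc on whose closure $\sup(u-\ell)<\inf(|\lambda|-\ell)$. The Poisson modification of $u-\ell$ in this disc gives an element of $\Sub$ which agrees with $u$ near infinity. By Lemma~\ref{dom} it lies in $\mathscr F$, and so it equals $u$. Hence $u$ is a solution, by Lemma~\ref{comp}.

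We have $|G|\le\|G\|_{X_0}e^u$ for $G\in N\cap X_0$. Apply this to the function $G_0$ of Lemma~\ref{red}. Since $G_0/\Pi$ has infinitely many zeros, Jensen's formula shows that $u$ is infinite. Lemma~\ref{red} also gives $N\subset\X_u$, while $\X_u=\Hs_u\subset N$ because $u\in\mathscr F$.
\end{proof}

The submodule $I(\Lambda)=\E(\Lambda)^\perp$ consists of all functions in $\X$ that vanish on $\Lambda$. If it is nonzero, it is stable with divisor $\Lambda$. If $I(\Lambda)=\Pol F$, it has no smaller stable submodule with this divisor. Otherwise $I(\Lambda)=\X_{u_0}$, where $u_0$ is an infinite solution, and Proposition~\ref{Xu} shows that $u_0$ is the largest element of $\Sub$.

We record a consequence of Jensen's formula and of $\mu(rU)=2\pi r$. If $w\ge0$ is subharmonic near $r\bar U$ and $\Delta w\le\mu$, then
\begin{equation}\label{mean}
\frac1{2\pi}\int_0^{2\pi}w(re^{i\theta})\,d\theta\le w(0)+r,\qquad\max_{|\lambda|\le r/2}w\le3(w(0)+r).
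\end{equation}
In particular, $0\le u_0-u\le C(1+|\lambda|)$ for every solution $u$.

The next result is the analogue for $A^\infty$ of the theorem of \cite{K1} on convolution equations.

\begin{prop}\label{small}
If $N$ contains a function $F\ne0$ of exponential type less than $1$, then $Y=\E(\Lambda)$.
\end{prop}

\begin{proof}
In case (\textit a) of Theorem~A, all nonzero elements of $N$ have type $1$. So $N=\X_u$ and $I(\Lambda)=\X_{u_0}$. After scaling, $\log|F|\le(1-\epsilon)|\lambda|$ for some $\epsilon>0$, and then $\log|F|\le u$.

We claim that if $v\in\Sub$, $v\le u$, and $v\le(1-\delta)|\lambda|$, then $v+\delta|\lambda|\le u$. Let $P$ be a Taylor polynomial of $e^{b\lambda}$, where $|b|=\delta$. Then $v+\log|P|\in\Sub$, so $v+\log|P|\le u$ by Lemma~\ref{comp}. Let the degree tend to infinity and maximize over $b$. This proves the claim.

Fix $0<\eta<1$, put $\delta=\eta\epsilon$, and define
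\[
v_t=\eta\log|F|+(1-\eta)\big((1-t)u+tu_0\big)\qquad(0\le t\le1).
\]
Then $v_t\in\Sub$, $v_t\le(1-\delta)|\lambda|$, and $v_0\le u$. Suppose $v_t\le u$. If $0\le t'-t\le\delta/C$, then $v_{t'}\le v_t+\delta(1+|\lambda|)\le u+\delta$ by the claim. Lemma~\ref{comp} improves this to $v_{t'}\le u$. After finitely many steps we reach $v_1\le u$. Letting $\eta\to0$ gives $u=u_0$.
\end{proof}

\section{Chains and Spectral Synthesis}\label{chains}

We say that $u$ is \emph{attached} to a generating function $F$ if $u-\log|F|=o(|\lambda|)$. There is at most one such $F$.

\begin{lem}\label{pot}
Let $u\le|\lambda|+O(\log|\lambda|)$ be subharmonic, with $\Delta u=2\pi\delta_\Lambda+\nu$ and $0\le\nu\le C\mu$.
\begin{enumerate}
\item If $\int(1+|\zeta|)^{-1}\,d\nu<\infty$, then $u$ is attached to a generating function $F$.
\item If $\nu(\C)=2\pi m<\infty$, then $u-\log|F|\ge(m-o(1))\log|\lambda|$. In particular, $F\in\X$.
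\end{enumerate}
\end{lem}

\begin{proof}
Put $p(\lambda)=\frac1{2\pi}\int\log|1-\lambda/\zeta|\,d\nu(\zeta)$. Then $u-p=\log|F|$, where $F$ is entire with divisor $\Lambda$. We have $|\nabla p(\lambda)|\le\int|\lambda-\zeta|^{-1}\,d\nu$. The disc $|\zeta-\lambda|<\delta|\lambda|$ contributes $O(\delta)$ to this integral. The rest tends to $0$ as $\lambda\to\infty$, by dominated convergence. So $p=o(|\lambda|)$, which proves (\textit a).

For (\textit b), split $\nu$ into a compactly supported part and a remainder of mass $2\pi\delta$, with $\delta$ small. The first contributes $(m-\delta)\log|\lambda|+O(1)$ to $p$. The second contributes at least $-\delta\log|\lambda|-O(1)$, because $|1-\lambda/\zeta|\ge\min(1,|\lambda-\zeta|)/(1+|\lambda|)$ and $\nu\le C\mu$.
\end{proof}

The following two results are proved in Section~\ref{mono}.

\begin{prop}\label{two}\hfill
\begin{enumerate}
\item Two solutions $u_1$, $u_2$ satisfy $u_1\le u_2$ or $u_2\le u_1$, unless they are attached to different generating functions.
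\item If $u$ is a solution and $F\in\X$ is a generating function, then $\log|F|\le u+O(\log|\lambda|)$, unless $u$ is attached to a generating function different from $F$.
\end{enumerate}
\end{prop}

\begin{lem}\label{slope}
Let $R_j\to\infty$, and let $w_j$ be continuous on $R_j\bar U$, with $w_j^+$ and $w_j^-$ subharmonic and $|\Delta w_j|\le\mu$. Suppose that
\[
w_j^\pm\le(\re\beta\lambda+s_j)^\pm\qquad(|\lambda|=R_j)
\]
for a complex number $\beta$ and real numbers $s_j$. If $w_j\to w$ locally uniformly and $w=\re\beta'\lambda+o(|\lambda|)$, then $|\beta'|\le C|\beta|$, with $C$ absolute.
\end{lem}

We can now list all solutions of \eqref{obst}. Assume that $I(\Lambda)=\X_{u_0}$, and define
\[
\tau(u)=\int(u_0-u)e^{-|\lambda|}\,dA.
\]
This is finite by \eqref{mean}, and it strictly reverses order.

\begin{prop}\label{param}\hfill
\begin{enumerate}
\item If $\Lambda$ is rigid, the solutions are totally ordered, and $\tau$ maps them bijectively onto $[0,\infty)$.
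\item If $\Lambda$ is movable, every solution $u\ne u_0$ is attached to some $F_b$. For each $b\in B$, the solutions $u\ne u_0$ attached to $F_b$ are totally ordered, and $\tau$ maps them bijectively onto $(0,\infty)$.
\end{enumerate}
\end{prop}

\begin{proof}
The ordering, and with it the injectivity of $\tau$, follows from Proposition~\ref{two}. Finite solutions are attached by Lemma~\ref{pot}. Suppose $\Lambda$ is movable and $u\ne u_0$ is infinite. For $c$ interior to $B$, Proposition~\ref{small} shows that $F_c\notin\X_u$. So $u$ is attached, by Proposition~\ref{two}.

Fix $t>0$. In the movable case fix also $b\in B$, and take $\Pi=F_b$. For $R>1$ and real $\sigma$, let $u_{R,\sigma}-\ell$ be the largest subharmonic function in $RU$ which is at most $\min(u_0-\ell,\sigma)$. Put $w=u_0-u_{R,\sigma}$.

Poisson modification and the argument of Lemma~\ref{comp} show that $u_{R,\sigma}-\ell$ is continuous, and harmonic wherever it lies strictly below $\min(u_0-\ell,\sigma)$. If it attains the value $\sigma$ in $RU$, it is constant. In either case it is harmonic in $\{w>0\}$, and so $w$ is subharmonic with $\Delta w\le\mu|_{E_{u_0}}$. Thus the Riesz measure of $u_{R,\sigma}-\ell$ is at most $\mu$, and it is supported where $u_{R,\sigma}=u_0=|\lambda|$.

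The boundary values of $w$ are $\gamma=(u_0-\ell-\sigma)^+$. Indeed, if $\Gamma$ is the Poisson integral of $\gamma$, then $u_0-\ell-\Gamma$ is a competitor, so that $(u_0-\ell-\sigma)^+\le w\le\Gamma$.

A change of $\sigma$ by $\delta$ changes $w$ by at most $|\delta|$. Moreover, $w=0$ for large $\sigma$, and $w\to\infty$ as $\sigma\to-\infty$. We may therefore choose $\sigma=\sigma(R)$ so that $\int_{RU}we^{-|\lambda|}\,dA=t$. Then $w(0)\le Ct$. By \eqref{mean} and the bound on $\Delta w$, the functions $w$ converge locally uniformly along a sequence $R_j\to\infty$, to a limit $u_0-u$. Lemma~\ref{comp} shows that $u$ is a solution. By \eqref{mean} and dominated convergence in the radial variable, $\tau(u)=t$. This proves (\textit a).

In the movable case $u$ is attached to some $F_{b'}$, and we must show that $b'=b$. Let $c$ be interior to $B$, and scale $F_c$ so that $\log|F_c|\le|\lambda|$. Then $\log|F_c|\le u_0$. The function $w_j=u_{R_j,\sigma(R_j)}-\log|F_c|$ is subharmonic, and it is nonnegative on the support of its Laplacian. So both $w_j^+$ and $w_j^-$ are subharmonic. On $|\lambda|=R_j$ we have
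\[
w_j=\min\{u_0-\log|F_c|,\ \re(b-c)\lambda+s_j\}
\]
for a constant $s_j$, and the first entry is nonnegative. Lemma~\ref{slope} gives $|b'-c|\le C|b-c|$. Now let $c\to b$.
\end{proof}

\begin{proof}[Proof of Theorem B]
If $I(\Lambda)=\Pol F$, then $\E(\Lambda)=Y_F$ is the only subspace with spectrum $\Lambda$. Also $\Lambda$ is rigid, since otherwise $I(\Lambda)$ would contain $F_c$ for all interior points $c$ of $B$. So we may assume that $I(\Lambda)=\X_{u_0}$.

In the rigid case, let $u_t$ be the solution with $\tau(u_t)=t$. In the movable case, fix $b\in\partial B$ and let $u_t$, for $t>0$, be the solution attached to $F_b$ with $\tau(u_t)=t$. Let $F$ be as in (\textit c). The sets $E_{u_t}$ decrease with $t$, so
\[
I=\{t\ge0\colon u_t\text{ is infinite}\}
\]
is an interval containing $0$. Let $\Ch$ consist of the spaces $\X_{u_t}^\perp$, $t\in I$, together with $Y_F$ if $F\in\X$ and $\Pol F$ is closed. If $F\in\X$, Proposition~\ref{two} shows that $F\in\X_{u_t}$ for all $t\in I$. Hence $\Ch$ is a chain, and its members are contained in $Y_F$.

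A generating function has type $1$ if an infinite solution is attached to it, or if it is as in Theorem~A(\textit a). By Theorem~A and Proposition~\ref{param}, our chains therefore contain every subspace with spectrum $\Lambda$. Suppose that $\Lambda$ is movable, and that one subspace other than $\E(\Lambda)$ contains another. If they lie in $\Ch_b$ and $\Ch_{b'}$ respectively, Theorem~A gives $\log|F_b|\le\log|F_{b'}|+o(|\lambda|)$. This forces $b=b'$, and proves (\textit a) and (\textit b).

If $F$ does not exist or $F\notin\X$, Lemma~\ref{pot} shows that no $u_t$ is finite. Then $\Ch$ is order isomorphic to $I=[0,\infty)$.

Suppose $F\in\X$ and $\Pol F$ is not closed. Its closure is then some $\X_u$, with $\log|F|\le u+O(\log|\lambda|)$. In the movable case, this inequality shows that $u=u_0$ or $u$ is attached to $F_b$. So in both cases $u=u_T$ for some $T$. Hence $Y_F\in\Ch$ and $I=[0,T]$.

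Finally, suppose $F\in\X$ and $\Pol F$ is closed, so that $F\notin X_{-k}$ for some $k$. If $u_t$ is finite, Lemma~\ref{pot} and the inequality $u_t\le|\lambda|$ give $\mu(E_{u_t})\le2\pi k$. Suppose $I$ has a largest element $T$. As $t\downarrow T$ we have $u_t\le u_T$ and $\tau(u_t)\to\tau(u_T)$, so $u_t\to u_T$ in $L^1_{\rm loc}$. The Riesz measures converge weakly, whence $\mu(E_{u_T})\le2\pi k$, a contradiction. Thus $I$ is half-open, and adjoining $Y_F$ makes $\Ch$ order isomorphic to $[0,1]$.
\end{proof}

The density condition in the Corollary says that $Y_F=\E(\Lambda)$. For generating functions of type less than $1$ it holds by Proposition~\ref{small}. The Corollary is therefore the statement that every chain in Theorem~B is a single point.

\section{A Monotonicity Estimate}\label{mono}

Suppose $w$ is continuous in $RU$ and both $w^+$ and $w^-$ are subharmonic. Define
\[
\Phi(r,w)=\frac1{r^4}\int_{rU}|\nabla w^+|^2\,dA\int_{rU}|\nabla w^-|^2\,dA\qquad(0<r<R).
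\]
We use the theorem of Alt, Caffarelli, and Friedman \cite{ACF} together with its case of equality, as stated in \cite[Theorems 2.4 and 2.9]{PSU}. First, $\Phi$ is nondecreasing in $r$. Second, if $\Phi(r_1,w)=\Phi(r_2,w)>0$ with $r_1<r_2$, then $w^\pm=k_\pm(\re\beta\lambda)^\pm$ in $r_2U$, for some $k_\pm>0$ and $|\beta|=1$. Caccioppoli's inequality gives
\begin{equation}\label{cacc}
\Phi(R/2,w)\le CR^{-4}\big(\sup w^+\big)^2\big(\sup w^-\big)^2.
\end{equation}
For $w=\re\beta\lambda$ we have $\Phi=(\pi/2)^2|\beta|^4$.

By the interior $W^{2,p}$ estimates, a locally bounded family of functions with $|\Delta w|\le C\mu$ is precompact in $C_{\rm loc}(\C)$, in $W^{1,2}_{\rm loc}(\C)$, and in $C^1_{\rm loc}(\C\setminus\{0\})$. In particular, $\Phi(r,\cdot)$ passes to locally uniform limits within such a family. The dilations $w^R(\lambda)=w(R\lambda)/R$ preserve the bound on the Laplacian, and $\Phi(r,w^R)=\Phi(Rr,w)$.

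\begin{proof}[Proof of Lemma \ref{slope}]
If $|s_j|\ge|\beta|R_j$, one of $w_j^\pm$ vanishes identically, by the maximum principle. Otherwise both are at most $2|\beta|R_j$. In either case, monotonicity and \eqref{cacc} give $\Phi(r,w_j)\le C|\beta|^4$ for $r\le R_j/2$. So $\Phi(r,w)\le C|\beta|^4$ for all $r$. Since $w^R\to\re\beta'\lambda$ locally uniformly, $\Phi(R,w)\to(\pi/2)^2|\beta'|^4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{two}]
We treat both parts together. In (\textit b), put $u_2=\log|F|$ and $u_1=u+nL+C$, where $L=\log|\lambda|$ for $|\lambda|\ge1$ and $L=(|\lambda|^2-1)/2$ in $U$. Choose $n,C\ge0$ so large that $u_2\le|\lambda|+nL+C$ in $\C$ and $u_1-u_2>0$ on $\bar U$. In both parts we then have
\[
u_i\le|\lambda|+O(\log|\lambda|),\qquad\Delta u_i=2\pi\delta_\Lambda+\nu_i,\qquad0\le\nu_i\le C\mu.
\]
On the support of $\nu_i$, the function $u_i$ is the larger of the two, and $u_i\ge|\lambda|$ there when $|\lambda|>1$.

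Put $w=u_1-u_2$. This function is continuous, and both $w^+$ and $w^-$ are subharmonic. If $w$ does not change sign, we have the desired inequality. Assume that it does. We must show that $u_1$ and $u_2$ are attached to different generating functions.

\emph{Step 1: $w$ is asymptotically linear at every scale.} The circular means of $u_i$ increase with the radius and $u_i\le|\lambda|+O(\log|\lambda|)$. Hence the mean of $|w|$ on $|\lambda|=r$ is $O(r)$, and $w=O(|\lambda|)$ by subharmonicity. By monotonicity and \eqref{cacc}, $\Phi(r,w)$ has a finite limit as $r\to\infty$. The limit is positive because neither $w^+$ nor $w^-$ is constant. Write it as $(\pi/2)^2\beta_0^4$.

Any limit $W$ of the dilations $w^R$, as $R\to\infty$, has $\Phi(r,W)=(\pi/2)^2\beta_0^4$ for all $r$. By the case of equality, and because $W$ is $C^1$ away from $0$, we get $W=\re\beta\lambda$ with $|\beta|=\beta_0$. Let $\beta(r)$ be the mean of $2\partial w$ on $|\lambda|=r$. By compactness,
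\begin{equation}\label{lin}
|\beta(r)|\to\beta_0,\qquad w(\lambda)=\re\beta(r)\lambda+o(r)\quad(|\lambda|\le2r).
\end{equation}

\emph{Step 2: $|w|$ is large on the supports of $\nu_1$ and $\nu_2$.} Consider the subharmonic function
\[
v=\tfrac12(u_1+u_2)=\max(u_1,u_2)-\tfrac12|w|.
\]
Let $|\lambda_0|=r$ and $0<\delta<1$, and take means over the disc with center $\lambda_0$ and radius $\delta r$. The mean of $|\lambda|$ is at most $(1+\delta^2)r$. By \eqref{lin}, the mean of $|w|$ is at least $2c\beta_0\delta r-o(r)$, with $c>0$ absolute. Thus
\[
v(\lambda_0)\le\big(1+\delta^2-c\beta_0\delta+o(1)\big)r.
\]
Fixing a small $\delta$, we obtain $\epsilon>0$ with $v\le(1-\epsilon)|\lambda|$ near infinity. Since $w=2(u_1-v)=-2(u_2-v)$, it follows that for large $|\lambda|$,
\begin{equation}\label{sep}
w\ge2\epsilon|\lambda|\ \text{ on }\operatorname{supp}\nu_1,\qquad w\le-2\epsilon|\lambda|\ \text{ on }\operatorname{supp}\nu_2.
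\end{equation}

\emph{Step 3: the measures $\nu_i$ are small.} Let $n_i$ be the density of $\nu_i$. The function $\beta(r)$ is locally absolutely continuous for $r>0$. Writing $\bar\partial$ in polar coordinates gives
\[
\beta'(r)=\frac1{2\pi}\int_0^{2\pi}e^{-i\theta}(n_1-n_2)(re^{i\theta})\,d\theta.
\]
By \eqref{lin} and \eqref{sep}, for almost all large $r$,
\begin{align*}
\frac d{dr}|\beta(r)|^2&=\frac1\pi\int_0^{2\pi}\re\big(\beta(r)e^{i\theta}\big)(n_1-n_2)(re^{i\theta})\,d\theta\\
&\ge\frac\epsilon\pi\int_0^{2\pi}(n_1+n_2)(re^{i\theta})\,d\theta.
\end{align*}
Since $\beta$ is bounded, integration in $r$ yields $\int(1+|\zeta|)^{-1}\,d\nu_i<\infty$. By Lemma~\ref{pot}, each $u_i$ is attached to a generating function. These functions are different, because $w$ is not $o(|\lambda|)$ by \eqref{lin}.
\end{proof}

This completes the proof of Theorem~B and its corollary.

\end{document}
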